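\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\defi}[1]{{\upshape\bfseries\sffamily #1}}
\newcommand{\bw}{\bigwedge\nolimits}
\newcommand{\oo}{\otimes}
\newcommand{\lra}{\longrightarrow}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\bb}[1]{\mathbb{#1}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Syz}{Syz}
\DeclareMathOperator{\Proj}{Proj}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}

\begin{document}

\title[Stability of syzygies of canonical curves]{Pure resolutions, Chow forms,\\ and stability of syzygies of canonical curves}
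\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that if a projective scheme has a pure Cohen--Macaulay resolution, then (semi)stability of its Chow form implies (semi)stability of each of its spaces of syzygies. It follows that all syzygy points of a smooth canonical curve of odd genus and maximal gonality are stable. This solves in odd genus the stability problem posed by Deopurkar, Fedorchuk and Swinarski, and shows that the quotients proposed by Farkas and Keel are birational models of the moduli space of curves. In even genus $g$ we prove that the $p$-th syzygy point of a general curve is stable when $p+2\leq g/30$.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A long-standing question about the moduli space $\overline{M}_g$ is whether its log canonical models, and ultimately its canonical model, can be constructed by geometric invariant theory. The Chow and Hilbert points of canonical curves give polarizations $s\lambda-\delta$ with $7+6/g\leq s\leq 8+4/g$, so they never reach the canonical slope $13/2$. Following a suggestion of Farkas and Keel, Deopurkar, Fedorchuk and Swinarski \cite{DFS} proposed to continue with syzygies. Let $C$ be a canonical curve of genus $g$, let $V=H^0(C,\omega_C)$, and write $\Gamma_jV$ for the Schur module of the hook $(2,1^{j-1})$. When $K_{p,2}(C,\omega_C)=0$, the subspace
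\[
K_{p+1,1}(C,\omega_C)\subset\Gamma_{p+1}V
\]
has dimension depending only on $g$ and $p$. The resulting point of a Grassmannian is the \defi{$p$-th syzygy point} of $C$. The Pl\"ucker polarization has slope
\[
8+\frac4g-\frac{(g-1)(g-2)}{g(g-p-1)},
\]
which for large $g$ crosses $13/2$ near $p=g/3$. The problem posed in \cite{DFS} is to prove that the $p$-th syzygy point of a general curve is (semi)stable under $\SL(V)$. The relevant range is $0\leq p\leq\lfloor g/2\rfloor-2$, after which the subspace is zero. Semistability is needed for the quotient to be non-empty, and stability makes it a birational model of $\overline{M}_g$.

For $p=0$ the syzygy point is the second Hilbert point. Alper, Fedorchuk and Smyth proved that it is semistable for a general curve \cite{AFS}, and Fedorchuk and Jensen extended this to all Gieseker--Petri general curves \cite{FJ}. The main theorem of \cite{DFS} gives generic semistability for $p=1$ in odd genus, by constructing monomial bases for the syzygies of the balanced ribbon. Genus six is analyzed in \cite{Fed}. To our knowledge, the only results for $p\geq2$ concern a few small genera, and generic stability in large genus was not known even for $p=0$.

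\medskip

We work over $\bb C$, and we consider curves that satisfy
\begin{equation}\label{eq:G}
K_{j,2}(C,\omega_C)=0\quad\text{for }j<\lfloor(g-1)/2\rfloor.
\end{equation}
Voisin proved that a general curve has this property \cite{V02,V05}. In odd genus, her theorem and that of Hirschowitz and Ramanan \cite{HR} show that it holds for every smooth curve of maximal gonality. Our first result solves the problem in odd genus, with an explicit generality condition.

\begin{theorem}\label{thm:odd}
Let $C$ be a smooth curve of genus $g=2k+1\geq5$ and gonality $k+2$. The $p$-th syzygy point of $C$ is stable for every $0\leq p\leq k-2$.
\end{theorem}

We also settle the test case studied in \cite{DFS}, where stability is ruled out by a $\bb G_m$-action.

\begin{theorem}\label{thm:ribbon}
The $p$-th syzygy point of the balanced canonical ribbon of genus $2k+1\geq5$ is semistable for every $0\leq p\leq k-2$.
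\end{theorem}

In even genus we treat a positive proportion of the values of $p$.

\begin{theorem}\label{thm:even}
Let $C$ be a smooth canonical curve of even genus $g$ satisfying \eqref{eq:G}. If $2\leq p+2\leq g/30$ then the $p$-th syzygy point of $C$ is stable.
\end{theorem}

We do not settle the remaining values of $p$ in even genus. Condition \eqref{eq:G} is not always enough there: a smooth curve of genus four on a quadric cone satisfies it, and has an unstable syzygy point.

Let $M_g^\circ\subset M_g$ be the open set of canonical curves satisfying \eqref{eq:G}, and let $\Syz_p$ be the closure in the Grassmannian of the set of their $p$-th syzygy points.

\begin{corollary}\label{cor:models}
For $g$ and $p$ as in Theorem~\ref{thm:odd} or Theorem~\ref{thm:even}, the natural map $M_g^\circ\to\Syz_p/\!/\SL_g$ is an injective birational morphism.
\end{corollary}

The first two theorems follow from a statement that is not specific to curves. Let $S=\Sym(V)$ and let $X\subset\Proj(S)$ be a non-empty closed subscheme of codimension $c\geq2$. We say that $X$ has a \defi{pure resolution} if the minimal free resolution of its homogeneous coordinate ring has length $c$ and has the form
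\begin{equation}\label{eq:pure}
0\lra K_c\oo S(-d_c)\lra\cdots\lra K_1\oo S(-d_1)\lra S.
\end{equation}
With $K_0=\bb C$ and $d_0=0$, the differentials give inclusions $K_j\subset K_{j-1}\oo\Sym^{d_j-d_{j-1}}V$. Each $K_j$ is therefore a subspace of $\bigotimes_{l=1}^j\Sym^{d_l-d_{l-1}}V$.

\begin{theorem}\label{thm:pure}
Suppose that $X$ has a pure resolution. If the Chow form of $X$ is stable (respectively semistable), then so is the subspace $K_j$, for every $1\leq j\leq c$.
\end{theorem}

The proof resembles that of the vanishing theorem of Raicu and Sam for bi-graded Koszul modules \cite[Theorem~3.2]{RS}, and of its singly-graded predecessor in \cite{AFPRW}. There, a linear space that misses a certain projective variety gives an exact Buchsbaum--Rim complex of vector bundles. A suitable twist removes the cohomology of all but two of its terms, and this forces a square matrix to be invertible. The determinant of that matrix is then a power of the Chow form of the variety, as observed in the singly-graded case in \cite{AFRW}.

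We work with the resolution \eqref{eq:pure}, restricted to a linear space that misses $X$, in place of the Buchsbaum--Rim complex. The twist is now by a homogeneous bundle with prescribed cohomology. Pairing a resolution with such a bundle is the device that Eisenbud and Schreyer used to prove the Boij--S\"oderberg conjectures \cite{ES09}; see also \cite{EFW}. As the linear space moves in its Grassmannian, we obtain a map of vector bundles
\[
K_j\oo\mc A\lra K_{j-1}\oo\mc A'
\]
whose determinant is a power of the Chow form of $X$. Formulas for Chow forms as determinants of complexes go back to Cayley (see \cite{KM,ES03}). What matters here is that this one involves a single differential of the resolution, so that it bounds the Hilbert--Mumford weight of $K_j$ in terms of those of $K_{j-1}$ and the Chow form.

In even genus the resolution is not pure and three terms survive. The third term contributes an error, which we estimate and compare with Mumford's bound for the Chow weight.

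\subsection*{Organization} Section~\ref{sec:prelim} fixes conventions on weights, Chow forms and homogeneous bundles. Theorem~\ref{thm:pure} is proved in Section~\ref{sec:pure}. Sections~\ref{sec:odd} and~\ref{sec:even} treat curves of odd and even genus, and Section~\ref{sec:models} deduces Corollary~\ref{cor:models}.

\section{Preliminaries}\label{sec:prelim}

Throughout, ``equivariant'' refers to the group $\SL(V)$.

\subsection{Weights}

Let $\rho$ be a one-parameter subgroup of $\SL(V)$ and let $W$ be a representation. For $0\neq v\in W$, we write $\ord_\rho(v)$ for the smallest $\rho$-weight occurring in $v$. The component of that weight is the \defi{initial form} of $v$. For a subspace $K\subset W$ of dimension $b>0$, with Pl\"ucker vector $\det K\in\bw^bW$, we set
\[
\mu_\rho(K)=\ord_\rho(\det K)/b.
\]
By the Hilbert--Mumford criterion, $v$ is stable (respectively semistable) if and only if $\ord_\rho(v)<0$ (respectively $\leq0$) for all non-trivial $\rho$. A subspace is (semi)stable when its Pl\"ucker vector is. We use three elementary facts.
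\begin{enumerate}
\item[(W1)] An equivariant linear map does not decrease $\ord_\rho$, and an injective one preserves it.
\item[(W2)] We have $\ord_\rho(v\oo v')=\ord_\rho(v)+\ord_\rho(v')$. The same holds for sections of equivariant vector bundles on an irreducible variety, since the product of the initial forms is non-zero.
\item[(W3)] A subspace $K$ has an \defi{adapted basis} $v_1,\dots,v_b$, meaning that the initial forms are linearly independent. For such a basis, $\sum_l\ord_\rho(v_l)=b\cdot\mu_\rho(K)$. Moreover, for vectors $f_l$ in any representation, $\ord_\rho(\sum_l v_l\oo f_l)=\min_l\,(\ord_\rho(v_l)+\ord_\rho(f_l))$.
\end{enumerate}

If $A$ has dimension $a$, then Cauchy's formula gives a natural inclusion
\begin{equation}\label{eq:cauchy}
\bb S_{(a^b)}W\oo(\det A)^{\oo b}\subset\bw^{ab}(W\oo A).
\end{equation}
The Schur module $\bb S_{(a^b)}W\subset(\bw^bW)^{\oo a}$ contains $(\det K)^{\oo a}$, and \eqref{eq:cauchy} carries this vector to the Pl\"ucker vector of $K\oo A$. The same is true for vector bundles.

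\subsection{Chow forms}

Let $\bb G$ be the Grassmannian of $(c-1)$-planes in $\bb P=\Proj(S)$, with tautological rank $c$ quotient $V\oo\mc O_{\bb G}\to\mc Q$ and $\mc O_{\bb G}(1)=\det\mc Q$. The universal plane $\bb F=\bb P_{\bb G}(\mc Q)$ has smooth projections
\[
\pi\colon\bb F\lra\bb G,\qquad q\colon\bb F\lra\bb P.
\]
On $\bb F$ we write $\mc O(1)$ for $q^*\mc O_{\bb P}(1)$. If $Y\subset\bb P$ is a variety of codimension $c$, then $\pi$ maps $q^{-1}(Y)$ birationally onto a hypersurface $D_Y$ of degree $\deg Y$. Suppose that $X$ has pure codimension $c$, with components $Y$ of multiplicities $m_Y$. Its \defi{Chow form} $\Ch_X\in H^0(\bb G,\mc O_{\bb G}(\deg X))$ is an equation of $\sum m_YD_Y$. We normalize its weight by
\[
\chi_\rho(X)=\frac{\ord_\rho(\Ch_X)}{c\cdot\deg X}.
\]

We need two results of Mumford. The first is that linearly stable curves are Chow stable \cite[Theorem~4.12]{Mum}. By Clifford's theorem, this applies to every smooth canonically embedded curve.

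The second is the estimate behind it. Let $C\subset\bb P$ be a smooth non-degenerate curve and let $n=\dim V$. Suppose that $\rho$ acts on a basis $x_1,\dots,x_n$ of $V$ with weights $w_1\geq\cdots\geq w_n$. Put $\tau_m=w_{n-m}-w_{n-m+1}$, and let $e_m$ be the degree of the base divisor of $\langle x_1,\dots,x_{n-m}\rangle$ on $C$. Then \cite[Theorem~2.9 and Corollary~4.11]{Mum} give
\begin{equation}\label{eq:mumford}
\ord_\rho(\Ch_C)\leq\sum_{m=1}^{n-1}\tau_m\Big(e_m+e_{m-1}-\frac{2m\deg C}{n}\Big).
\end{equation}

\subsection{Bott's theorem}\label{subsec:bott}

Let $\mc R=\ker(\pi^*\mc Q\to\mc O(1))$. Given a set of integers $Z=\{z_1<\cdots<z_{c-1}\}$, define a dominant weight $\nu$ by $\nu_l=l-z_l$. We let
\[
\mc E=\bb S_\nu\mc R,\qquad r=\operatorname{rank}(\mc E),\qquad s(d)=\#\{z\in Z:z<d\}.
\]
By Bott's theorem \cite[Corollary~4.1.9]{Wey}, all direct images of $\mc E(-d)$ under $\pi$ vanish when $d\in Z$. When $d\notin Z$, the only non-zero one is
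\[
\mc A_d=R^{s(d)}\pi_*\mc E(-d).
\]
It is a Schur functor of $\mc Q$ of degree $|\nu|-d$, and it equals $\bb S_{(-d,\nu)}\mc Q$ if $s(d)=0$. Its rank $a_d$ and its degree are
\begin{equation}\label{eq:rank-degree}
a_d=\frac{r}{(c-1)!}\prod_{z\in Z}|d-z|,\qquad \deg(\det\mc A_d)=a_d\cdot\frac{|\nu|-d}{c}.
\end{equation}
All of these depend on $Z$, which will be specified each time.

\section{Pure resolutions}\label{sec:pure}

By the Hilbert--Mumford criterion, Theorem~\ref{thm:pure} follows from the next inequality.

\begin{theorem}\label{thm:inequality}
If $X$ has the pure resolution \eqref{eq:pure}, then for every one-parameter subgroup $\rho$ and every $1\leq j\leq c$ we have
\[
\mu_\rho(K_j)\leq d_j\cdot\chi_\rho(X).
\]
\end{theorem}

We set up the construction in enough generality to use it again in Section~\ref{sec:even}. Fix $Z$ as in Section~\ref{subsec:bott}. Let $\mc F_\bullet$ be a bounded complex on $\bb F$ with terms $\mc F_j=\bigoplus_d\pi^*\mc B_{j,d}\oo\mc O(-d)$, where the $\mc B_{j,d}$ are vector bundles on $\bb G$. There is a spectral sequence
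\[
E_1^{-j,s}=\bigoplus_{d\notin Z,\ s(d)=s}\mc B_{j,d}\oo\mc A_d\ \Longrightarrow\ R^{s-j}\pi_*(\mc F_\bullet\oo\mc E).
\]
Suppose that for each $h$ at most one position with $j-s=h$ is occupied, and call the term there $\mc U_h$. At most one differential enters each term and at most one leaves it. The differentials therefore form a complex $\mc U_\bullet=\mc U(\mc F_\bullet)$, whose $h$-th homology is $R^{-h}\pi_*(\mc F_\bullet\oo\mc E)$. This complex is equivariant if $\mc F_\bullet$ is. It is functorial for maps between complexes that together occupy at most one position for each $h$.

Now let $X$ have pure codimension $c$, and let $\mc F_\bullet$ be the pull-back to $\bb F$ of its sheafified minimal resolution. Since $q$ is flat, $\mc F_\bullet$ resolves $\mc O_{q^{-1}(X)}$. It follows that $\mc U(\mc F_\bullet)$, when defined, is exact in positive degrees and has zeroth homology
\[
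\mc T=\pi_*\big(\mc E|_{q^{-1}(X)}\big).
\]

\begin{lemma}\label{lem:det}
Suppose that
\[
0\lra\mc U_2\overset{\alpha}{\lra}\mc U_1\overset{\beta}{\lra}\mc U_0\lra\mc T\lra0
\]
is exact, with $\mc U_h$ locally free of rank $n_h$. Then $n_1=n_0+n_2$ and
\[
\det\mc U_0\oo\det\mc U_1^\vee\oo\det\mc U_2\simeq\mc O_{\bb G}(r\deg X).
\]
Let $\beta^\flat\colon\det\mc U_1\to\bw^{n_2}\mc U_1\oo\det\mc U_0$ be comultiplication followed by $\bw^{n_0}\beta$. Up to a non-zero scalar,
\[
\beta^\flat=\Ch_X^{\,r}\cdot\bw^{n_2}\alpha.
\]
In particular, if $\mc U_2=0$ then $\det\beta=\Ch_X^{\,r}$ up to a non-zero scalar.
\end{lemma}

\begin{proof}
The sheaf $\mc T$ is supported on $\bigcup D_Y$, which gives the equality of ranks. Since $q$ is smooth and $q^{-1}(Y)\to D_Y$ is birational, $\mc T$ has length $r\cdot m_Y$ at the generic point of $D_Y$.

At the generic point of $\bb G$, both $\beta^\flat$ and $\bw^{n_2}\alpha$ span the line $\det(\ker\beta)$. Their ratio $f$ is thus a non-zero rational section of $\det\mc U_0\oo\det\mc U_1^\vee\oo\det\mc U_2$. Over the local ring at a point of codimension one, the image of $\beta$ is free, so we can write $\mc U_1=\mc U_2\oplus\mc U'$. Up to a unit, $f$ is the determinant of $\beta|_{\mc U'}$, and its valuation is the length of $\mc T$. The divisor of $f$ is therefore $r\sum m_YD_Y$.
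\end{proof}

A line bundle on $\bb G$ has a unique $\SL(V)$-linearization, so the isomorphisms between determinant bundles used below are equivariant.

\begin{proof}[Proof of Theorem~\ref{thm:inequality}]
Take $Z=\{d_0,\dots,d_c\}\setminus\{d_{j-1},d_j\}$. Only two terms of the resolution survive, and $s(d_{j-1})=s(d_j)=j-1$. We get an exact sequence
\[
0\lra K_j\oo\mc A_{d_j}\overset{\beta}{\lra}K_{j-1}\oo\mc A_{d_{j-1}}\lra\mc T\lra0,
\]
where $\beta$ is the differential of the first page. By Lemma~\ref{lem:det}, the two bundles have the same rank $N$, and $\det\beta$ is a non-zero multiple of $\Ch_X^{\,r}$. Comparing degrees by \eqref{eq:rank-degree} gives $r\deg X=N(d_j-d_{j-1})/c$. Hence
\begin{equation}\label{eq:ord-det}
\ord_\rho(\det\beta)=N\cdot(d_j-d_{j-1})\cdot\chi_\rho(X).
\end{equation}

Choose adapted bases $\{v_l\}$ of $K_j$ and $\{v'_m\}$ of $K_{j-1}$, with orders $o_l$ and $o'_m$. Write $v_l=\sum_mv'_m\oo f_{ml}$, where $f_{ml}\in\Sym^{d_j-d_{j-1}}V$. By (W3),
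\[
\ord_\rho(f_{ml})\geq o_l-o'_m.
\]
In these bases $\beta$ is a block matrix. Its $(m,l)$ block is obtained from $f_{ml}$ through the equivariant multiplication map $\Sym^{d_j-d_{j-1}}V\oo\mc A_{d_j}\to\mc A_{d_{j-1}}$. Thus $\det\beta=\Delta(f_{ml})$, where $\Delta$ is an equivariant polynomial map from matrices of forms to $H^0(\bb G,\mc O_{\bb G}(r\deg X))$. The map $\Delta$ is homogeneous of degree $a_{d_j}$ in each column and of degree $a_{d_{j-1}}$ in each row. Therefore
\[
\rho(t)\cdot\det\beta=\Delta\big(\rho(t)f_{ml}\big)=t^{N(\mu_\rho(K_j)-\mu_\rho(K_{j-1}))}\cdot\Delta\big(t^{o'_m-o_l}\rho(t)f_{ml}\big).
\]
The last factor is regular at $t=0$. Together with \eqref{eq:ord-det}, this shows that
\[
\mu_\rho(K_j)-\mu_\rho(K_{j-1})\leq(d_j-d_{j-1})\cdot\chi_\rho(X).
\]
Since $\mu_\rho(K_0)=d_0=0$, the theorem follows by induction on $j$.
\end{proof}

\section{Curves of odd genus}\label{sec:odd}

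Let $C$ be a smooth canonical curve or a canonical ribbon of genus $g$, with ideal $I$. Its coordinate ring is Gorenstein of codimension $c=g-2$ and regularity three (for ribbons, see \cite{BE}). Dropping $(C,\omega_C)$ from the notation, we have
\begin{equation}\label{eq:duality}
K_{j,1}\simeq K_{g-2-j,2}^\vee.
\end{equation}
We realize $\Gamma_jV$ as the kernel of the Koszul map $\Sym^2V\oo\bw^{j-1}V\to\Sym^3V\oo\bw^{j-2}V$. Then
\[
K_{j,1}=\Gamma_jV\cap\big(I_2\oo\bw^{j-1}V\big).
\]
The differentials of the linear strand of the resolution are induced by the inclusions $\Gamma_jV\subset\Gamma_{j-1}V\oo V$. By (W1), the weight of $K_{j,1}$ is the same in $\Gamma_jV$ as in $\Sym^2V\oo V^{\oo(j-1)}$.

If $g=2k+1$ and \eqref{eq:G} holds, then \eqref{eq:duality} shows that $C$ has a pure resolution with degrees
\[
(0,\,2,3,\dots,k,\,k+2,\dots,2k,\,2k+2).
\]
For $0\leq p\leq k-2$, the space $K_{p+1}$ of \eqref{eq:pure} is the $p$-th syzygy point.

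\begin{proof}[Proof of Theorem~\ref{thm:odd}]
The curve satisfies \eqref{eq:G} by \cite{HR,V05}, and it is Chow stable by Mumford's theorem. Theorem~\ref{thm:pure} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ribbon}]
The balanced ribbon has Clifford index $k$. It therefore satisfies \eqref{eq:G} by the Canonical Ribbon Conjecture, proved in \cite{Deo} and \cite[Theorem~1.3]{RS}. Its $m$-th Hilbert point is semistable for every $m\geq2$ by \cite{AFS}. The Chow weight is a positive multiple of the coefficient of $m^2$ in the Hilbert weight \cite[Proposition~2.11]{Mum}, so the ribbon is Chow semistable. Theorem~\ref{thm:pure} applies again.
\end{proof}

\section{Curves of even genus}\label{sec:even}

In this section $C$ is a smooth canonical curve of genus $g=2k\geq60$ satisfying \eqref{eq:G}, and $c=g-2$. By \eqref{eq:duality}, apart from its first and last terms the resolution consists of $K_{j,1}$ for $1\leq j\leq k-1$ and $K_{j,2}$ for $k-1\leq j\leq g-3$. Thus each degree in
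\[
D=\{2,3,\dots,g-1\}\cup\{g+1\}
\]
occurs in exactly one homological position. The Hilbert series gives
\begin{equation}\label{eq:betti}
\dim K_{d-1,1}=\binom{g+1}{d}\frac{(d-1)(g-d)(g+1-2d)}{g(g+1)}\qquad(2\leq d\leq k).
\end{equation}
Put $b=\dim K_{k-1,1}=\dim K_{k-1,2}$. Let
\[
\sigma\in H^0\big(\bb G,\bw^b\Gamma_{k-1}\mc Q\big)
\]
be the image of $\det K_{k-1,1}$, and set $\overline\mu_\rho=\ord_\rho(\sigma)/b$. This is the error term. As before, $\rho$ has weights $w_1\geq\cdots\geq w_g$ on a basis of $V$. We write $T$ for the diagonal torus and $\|\rho\|^2=\sum w_l^2$.

\begin{proposition}\label{prop:error}
The section $\sigma$ is non-zero, and
\[
\overline\mu_\rho\leq-\frac{g}{g-2}\,w_g+\frac34\,\|\rho\|.
\]
\end{proposition}

\begin{proposition}\label{prop:three}
For $2\leq i\leq k-1$ we have
\[
\mu_\rho(K_{i-1,1})\leq\frac{i}{k(g+1-2i)}\Big(\overline\mu_\rho+k(g-2i)\,\chi_\rho(C)\Big).
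\]
\end{proposition}

\subsection{Comparison with an equivariant complex}

Let $\mc F_\bullet$ be the pull-back to $\bb F$ of the resolution of $C$. Let $\mc L_\bullet\subset\mc F_\bullet$ be the subcomplex with $\mc L_0=\mc O$ and $\mc L_j=K_{j,1}\oo\mc O(-j-1)$. We also consider the equivariant complex $\mc G_\bullet$ with
\[
\mc G_0=\mc O,\qquad\mc G_j=\pi^*\Gamma_j\mc Q\oo\mc O(-j-1)\quad(1\leq j\leq c).
\]
On each fiber of $\pi$ this is the sheafified minimal resolution of the quotient by the square of the maximal ideal, so $\mc G_\bullet$ is exact. The maps $K_{j,1}\oo\mc O_{\bb G}\to\Gamma_j\mc Q$ give a morphism $\mc L_\bullet\to\mc G_\bullet$.

\begin{proof}[Proof of Proposition~\ref{prop:error}]
Take $Z=D\setminus\{k,k+1\}$, so that $s(k)=s(k+1)=k-2$. The complex $\mc U(\mc F_\bullet)$ is an injective map between bundles of equal rank,
\[
(K_{k-1,1}\oo\mc A_k)\oplus(K_{k-1,2}\oo\mc A_{k+1})\lra\mc A_0.
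\]
Its restriction $\iota$ to the first summand is $\mc U(\mc L_\bullet)$. By functoriality, $\iota$ factors through the equivariant map $\Gamma_{k-1}\mc Q\oo\mc A_k\to\mc A_0$ in $\mc U(\mc G_\bullet)$. In particular $\sigma\neq0$. From \eqref{eq:rank-degree} we get $a_k/a_{k+1}=(k+1)/k$, so the rank $N=ba_k$ of $\iota$ satisfies $N>a_0/2$.

Consider the non-zero section $u=\bw^N\iota$ of $\bw^N\mc A_0\oo(\det\mc A_k)^{-b}$. By \eqref{eq:cauchy}, it is the image of $\sigma^{\oo a_k}$ under an equivariant map. Hence
\[
N\cdot\overline\mu_\rho\leq\ord_\rho(u).
\]
The largest $\rho$-weight on the sections of an equivariant bundle is attained by an eigenvector for some Borel subgroup containing $T$. Such a section does not vanish on the open Borel orbit, and this orbit contains a $T$-fixed point. So $\ord_\rho(u)$ is at most a weight of the fiber at a $T$-fixed point of $\bb G$.

At that point $\mc Q$ has $g-2$ of the weights $w_l$. Their mean $\overline w$ is at most $-2w_g/(g-2)$, and the mean weight of $\mc A_d$ is $(|\nu|-d)\overline w$. Let $\varsigma$ be the standard deviation of the weights of $\mc A_0$. By Cauchy--Schwarz, the mean of any $N\geq a_0/2$ of these weights exceeds the overall mean by at most $\varsigma\sqrt{(a_0-N)/N}\leq\varsigma$. We conclude that
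\[
\overline\mu_\rho\leq k\overline w+\varsigma\leq-\frac{g}{g-2}\,w_g+\varsigma.
\]

As a representation of $\mathfrak{sl}_c$, the fiber of $\mc A_0$ is irreducible with highest weight
\[
(2,1^{k-2},(-1)^{k-2},-2).
\]
The Casimir operator of the trace form acts on it by the scalar $c^2/2+3c+4$. Summing over the weights of $\mc Q$, it follows that
\[
\varsigma^2=\frac{c^2/2+3c+4}{c^2-1}\sum(w_l-\overline w)^2\leq\frac9{16}\|\rho\|^2,
\]
where the inequality uses $c\geq58$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:three}]
Take $Z=D\setminus\{i,k\}$, so that $s(i)=i-2$ and $s(k)=k-3$. Now $\mc U(\mc L_\bullet)=\mc U(\mc F_\bullet)$, and this gives an exact sequence
\[
0\lra K_{k-1,1}\oo\mc A_k\overset{\alpha}{\lra}K_{i-1,1}\oo\mc A_i\overset{\beta}{\lra}\mc A_0\lra\mc T\lra0.
\]
Its first three terms map, by the identity on $\mc A_0$, to the equivariant exact complex $\mc U(\mc G_\bullet)$:
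\[
0\lra\Gamma_{k-1}\mc Q\oo\mc A_k\overset{\psi}{\lra}\Gamma_{i-1}\mc Q\oo\mc A_i\overset{\phi}{\lra}\mc A_0\lra0.
\]
Let $n_2,n_1,n_0$ be the ranks in the first sequence. We push the identity $\beta^\flat=\Ch_C^{\,r}\cdot\bw^{n_2}\alpha$ of Lemma~\ref{lem:det} forward to $\bw^{n_2}(\Gamma_{i-1}\mc Q\oo\mc A_i)$, twisted by the appropriate line bundle.

The left side is obtained from $(\det K_{i-1,1})^{\oo a_i}$ by applying \eqref{eq:cauchy} and contracting with $\bw^{n_0}\phi$. These operations are linear and equivariant, so its order is at least $n_1\mu_\rho(K_{i-1,1})$. The right side is $\Ch_C^{\,r}$ times the image of $\sigma^{\oo a_k}$ under \eqref{eq:cauchy} and $\bw^{n_2}\psi$. These two maps are equivariant and injective. By (W1) and (W2),
\[
n_1\cdot\mu_\rho(K_{i-1,1})\leq r\cdot\ord_\rho(\Ch_C)+n_2\cdot\overline\mu_\rho.
\]
Lemma~\ref{lem:det} and \eqref{eq:rank-degree} give $r\deg C=(n_1i-n_2k)/c$. With $\varepsilon=n_2/n_1$, we obtain
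\[
\mu_\rho(K_{i-1,1})\leq\varepsilon\cdot\overline\mu_\rho+(i-\varepsilon k)\cdot\chi_\rho(C).
\]

It remains to compute $\varepsilon$. For $d\in\{i,k\}$ we have
\[
\prod_{z\in Z}|d-z|=\frac{d!\,(g+1-d)!}{d(d-1)(g-d)(k-i)}.
\]
By \eqref{eq:betti}, the rank of $K_{d-1,1}\oo\mc A_d$ is $(g+1-2d)/d$ times a factor that is the same for both values of $d$. Thus $\varepsilon=i/(k(g+1-2i))$, and the proposition follows.
\end{proof}

\subsection{The Chow weight}

With the notation of \eqref{eq:mumford}, define
\[
\eta_m=m-\frac{g\,(e_m+e_{m-1})}{4(g-1)}\qquad(1\leq m\leq g-1).
\]
Since $\deg C=2g-2$, Mumford's estimate becomes
\begin{equation}\label{eq:chow-bound}
k(g-2)\cdot\chi_\rho(C)\leq-\sum_{m=1}^{g-1}\tau_m\eta_m.
\end{equation}

\begin{lemma}\label{lem:eta}
We have $\eta_m\geq\frac m2+\frac{g-2m}{4(g-1)}$ for $m\leq k-1$, and $\eta_m\geq\frac{g-1}{10}$ for $m\geq k$.
\end{lemma}

\begin{proof}
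By \eqref{eq:G} and the Green--Lazarsfeld non-vanishing theorem \cite[Appendix]{Gre}, the Clifford index of $C$ is at least $k-1$. Let $m\leq g-2$ and let $B$ be the base divisor of degree $e_m$. Then $h^1(B)\geq g-m\geq2$, and Riemann--Roch gives $h^0(B)-1\geq e_m-m$. If $h^0(B)=1$ then $e_m\leq m$. Otherwise $B$ contributes to the Clifford index, so
\[
k-1\leq e_m-2(h^0(B)-1)\leq2m-e_m.
\]
In both cases $e_m\leq\max\{m,\,2m-k+1\}\leq3m/2$.

For $m\leq k-1$ we get $e_m+e_{m-1}\leq2m-1$, which is the first bound. For $k\leq m\leq g-2$ we get $e_m+e_{m-1}\leq3m$, so $\eta_m\geq m/5\geq g/10$. For $m=g-1$ we have $e_m=2m$, so $e_m+e_{m-1}\leq7m/2$ and $\eta_m\geq m/10$. The last two steps use $g\geq36$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:even}]
Put $i=p+2$. The hypothesis gives $g\geq60$, $i\leq k-1$, and $\frac{g-2i}{g-2}>\frac{14}{15}$. Let $\rho$ be non-trivial. In additive notation, $\rho=\sum\tau_m\rho_m$, where $\rho_m$ has weight $m/g$ on the first $g-m$ basis vectors and weight $m/g-1$ on the others. The $\tau_m$ are non-negative and not all zero, and $\|\rho_m\|^2=m(g-m)/g$. After replacing $\rho$ by a multiple, we may assume that
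\[
\rho'=\sum_{m\leq5}\tau_m\rho_m\quad\text{and}\quad\rho''=\sum_{m\geq6}\tau_m\rho_m
\]
have integer weights.

Choose a non-zero $T$-weight component of $\sigma$ whose $\rho''$-weight is $\ord_{\rho''}(\sigma)$. Every weight occurring in $\sigma$ is a weight of $V^{\oo bk}$, so the $\rho'$-weight of this component is at most $b\sum_{m\leq5}\tau_mm/2$. Applying Proposition~\ref{prop:error} to $\rho''$, and using the triangle inequality, we find that
\[
\overline\mu_\rho\leq\sum_m\tau_mt_m,\qquad\text{where }
t_m=\begin{cases}m/2&\text{if }m\leq5,\\[2pt] 1+\frac34\sqrt{m(g-m)/g}&\text{if }m\geq6.\end{cases}
\]
Proposition~\ref{prop:three} and \eqref{eq:chow-bound} now give
\[
\mu_\rho(K_{p+1,1})\leq\frac{i}{k(g+1-2i)}\sum_m\tau_m\Big(t_m-\frac{14}{15}\eta_m\Big).
\]
We check with Lemma~\ref{lem:eta} that $t_m<\frac{14}{15}\eta_m$ for every $m$.
\begin{itemize}
\item If $m\leq5$ then $\eta_m\geq\frac m2+\frac15$, and the inequality follows from $\frac m{30}<\frac{14}{75}$.
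\item If $m=6$ then $\eta_m\geq3.2$, so $t_m<2.84<\frac{14}{15}\eta_m$.
\item If $7\leq m\leq k-1$ then $t_m\leq1+\frac34\sqrt m<\frac{7m}{15}\leq\frac{14}{15}\eta_m$.
\item If $m\geq k$ then $t_m\leq1+\frac38\sqrt g<\frac{14}{15}\cdot\frac{g-1}{10}$, because $g\geq60$.
\end{itemize}
Hence $\mu_\rho(K_{p+1,1})<0$, and the syzygy point is stable.
\end{proof}

\section{Birational models}\label{sec:models}

\begin{proof}[Proof of Corollary~\ref{cor:models}]
The spaces $K_{p+1,1}$ have constant dimension on the locus of canonical curves satisfying \eqref{eq:G}, so they define an equivariant morphism from that locus to $\Syz_p$. Its image consists of stable points by Theorems~\ref{thm:odd} and~\ref{thm:even}. We obtain a morphism $M_g^\circ\to\Syz_p/\!/\SL_g$, which is dominant by the definition of $\Syz_p$.

The quotient separates stable orbits, so for injectivity it suffices to recover $C\subset\bb P$ from $K_{p+1,1}$. Let $F_\bullet$ be the minimal resolution. In our range, $F_j=K_{j,1}\oo S(-j-1)$ for $1\leq j\leq p+1$. We claim that for $1\leq j\leq p$, the space $K_{j,1}$ is the smallest subspace $K'\subset\Gamma_jV$ with $K_{j+1,1}\subset K'\oo V$. If not, a non-zero functional on $K_{j,1}$ vanishing on $K'$ would be both a minimal generator of $F_j^\vee$ and a cycle in $F_\bullet^\vee$. This is impossible, since $F_\bullet^\vee$ is minimal and is exact at $F_j^\vee$ for $j<c$.

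Thus $K_{p+1,1}$ determines $K_{1,1}=I_2$, which generates the ideal of $C$. The morphism is therefore injective, and an injective dominant morphism of complex varieties is birational.
\end{proof}

\end{document}
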